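\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The facet edge exponent of three-dimensional corner growth is $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract:} Let $g$ be the shape function of directed last passage
percolation on $\Z^3$ with exponential weights. We prove that, as $z\downarrow0$,
$$
g(x,y,z)-g(x,y,0)\sim\gamma\,(\sqrt x+\sqrt y)^{4/3}(xy)^{-1/6}\,z^{2/3},
$$
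where $\gamma\in(0,\infty)$ is the growth rate of a stack of independent directed
landscapes. Thus the limit surface of three-dimensional corner growth leaves each
wall with exponent $3/2$. The formula holds up to constant factors whenever
$z\le\min(x,y)$. In a region close to the axes it holds, with the same $\gamma$,
for every nondegenerate weight law with an exponential moment. Up to the value of
$\gamma$, this is the boundary behaviour that follows from the growth equation
conjectured by Olejarz, Krapivsky, Redner and Mallick, and it excludes the mixed
equations suggested as corrections to theirs.

\section{Introduction}

In three-dimensional \emph{corner growth}, unit cubes are piled up in an octant.
A cube is added at rate $1$ once its three lower faces rest on cubes or on the
walls. This is a \emph{last passage percolation} (LPP) model. Let $\omega(v)$,
$v\in\Z^3$, be independent exponential variables of mean $1$, and set
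$$
G(v,v')=\max_{\pi}\sum_{w\in\pi}\omega(w),
$$
the maximum being over directed paths from $v$ to $v'$, both ends included. The
cube $v$ is added at time $G(0,v)$, and the rescaled pile converges to
$\{g\le1\}$, where
$$
g(x,y,z)=\lim_{n\to\infty}\frac1n\,
G\big(0,(\lfloor nx\rfloor,\lfloor ny\rfloor,\lfloor nz\rfloor)\big)
$$
is the \emph{shape function}; see \textsc{Martin} \cite{Martin}. On a face of the
octant, the coupling of \textsc{Rost} \cite{Rost} with the totally asymmetric
simple exclusion process gives $g(x,y,0)=(\sqrt x+\sqrt y)^2$. No value of $g$ is
known in the interior. The solvable growth models of this dimension, such as that
of \textsc{Borodin} and \textsc{Ferrari} \cite{BF}, belong to a different,
anisotropic class. For general weights, \textsc{Baslingker}, \textsc{Spivak} and
\textsc{Vir\'ag} \cite{BSV} have recently determined the diagonal value of the
shape function up to constant factors.

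We ask how $g$ leaves the face $z=0$. In the plane, the corresponding question
was settled by \textsc{Martin} \cite{Martin}: for weights of mean $\mu$ and
variance $\tau^2$, under a moment condition, the shape function at $(1,y)$ is
$\mu+2\tau\sqrt y+o(\sqrt y)$. In higher dimension he proved continuity at the
boundary. For bounded positive weights, his argument places
$$
\Delta(x,y,z)=g(x,y,z)-g(x,y,0)
$$
between multiples of $z$ and of $\sqrt{z\log(1/z)}$. We know of no earlier
determination of the order of $\Delta$ for a nondegenerate weight law.

Our main result (Theorem \ref{th:main}) gives the exact asymptotics of $\Delta$.
The exponent is $2/3$, the dependence on $(x,y)$ is explicit, and the remaining
constant $\gamma$ is universal. It follows that the limit surface obeys the $3/2$
law, which is familiar at facet edges of crystals in equilibrium \cite{PT,FS}.
Theorem \ref{th:uniform} gives the order of $\Delta$ uniformly in the whole range
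$z\le\min(x,y)$. Theorem \ref{th:slab} describes passage times in thin slabs, and
Theorem \ref{th:general} treats general weights near an axis.

\textsc{Olejarz}, \textsc{Krapivsky}, \textsc{Redner} and \textsc{Mallick}
\cite{OKRM} found two candidate equations for the limit surface and conjectured
that the first one is exact. It predicts a diagonal speed $1/8$, whereas the
simulations of \textsc{Singh} and \textsc{Rajesh} \cite{SR} give $0.12606(2)$.
These authors suggested that a linear combination of the two candidates might be
correct; see also \cite{Reply}. Corollary \ref{co:mix} shows that no combination
involving the second candidate is. We do not compute $\gamma$, and we neither
prove nor disprove the first equation.

A path in $\Z^3$ crosses a sequence of independent planar layers and chooses
where to switch from one to the next. In direction $(x,y,z)$ it spends a length
of order $1/z$ in each layer, where it can gain a fluctuation of order
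$z^{-1/3}$. This explains the exponent. The main difficulty is to exchange two
limits: the scaling limit concerns a fixed number of layers, while $g$ involves
infinitely many.

We use three couplings. The first compares a layer with the LPP model with
boundary weights. An identity of \textsc{Rains} \cite{Rains}, in the form given by
\textsc{Emrah}, \textsc{Janjigian} and \textsc{Sepp\"al\"ainen} \cite{EJS}, then
bounds exponential moments uniformly in the direction. We free the endpoints by
extending paths, as \textsc{Basu}, \textsc{Sidoravicius} and \textsc{Sly}
\cite{BSS} do. The second coupling, due to \textsc{Dauvergne} and \textsc{Vir\'ag}
\cite{DV}, replaces each layer by a directed landscape \cite{DOV}. The third is
the strong approximation of \cite{KMT}, used as in \cite{GW,BM,MZ}.

To exchange the limits, we bound $g$ by a submultiplicative fractional moment of a
block of $k$ layers, in the manner of \textsc{Comets} and \textsc{Vargas}
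\cite{CV}. A concentration estimate across the layers shows that this bound is
sharp for large $k$. Balancing concentration against the number of possible
endpoints goes back to \textsc{Alexander} \cite{Alexander}, and it is also the
basis of \cite[Lemma 3.2]{Martin}.

\medskip
Section \ref{sec:results} states and discusses the results. Section \ref{sec:DL}
introduces stacks of landscapes and defines $\gamma$. Section \ref{sec:LPP}
describes the couplings and the block inequality. The proofs are gathered in
Section \ref{sec:proofs}.

\section{Boundary results}
\label{sec:results}

A \emph{directed path} is a finite sequence of sites in which each step increases
one coordinate by $1$. Vectors are compared coordinatewise. By
\cite[Proposition 2.1 and Theorem 2.3]{Martin}, the limit defining $g$ exists
a.s.\ and in $L^1$, and $g$ is continuous, concave and homogeneous of degree $1$ on
$[0,\infty)^3$. It is also nondecreasing. For $x,y>0$, let
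$$
\sigma(x,y)=(\sqrt x+\sqrt y)^{4/3}(xy)^{-1/6}.
$$
This is the scale of the planar fluctuations, and it is homogeneous of degree
$1/3$. In all statements, $\gamma$ is the constant of Definition \ref{def:gamma}
below.

\begin{theorem}
\label{th:main}
We have $0<\gamma<\infty$ and, for all $x,y>0$,
$$
\lim_{z\downarrow0}\frac{g(x,y,z)-(\sqrt x+\sqrt y)^2}{z^{2/3}}
=\gamma\,\sigma(x,y).
$$
\end{theorem}

Let $\varphi(x,y)=\sup\{z:g(x,y,z)\le1\}$ be the height of the limit surface. Take
$x,y>0$ on the curve $\sqrt x+\sqrt y=1$, along which the surface meets the floor.
By homogeneity, $z=\varphi((1-\eps)x,(1-\eps)y)$ solves
$\Delta(x,y,z/(1-\eps))=\eps/(1-\eps)$. Theorem \ref{th:main} therefore gives the
$3/2$ law:
$$
\varphi\big((1-\eps)x,(1-\eps)y\big)\sim\gamma^{-3/2}(xy)^{1/4}\,\eps^{3/2}
\qquad(\eps\downarrow0).
$$

The next result needs no limit. Since $g$ is symmetric, it applies at every
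interior point, with $z$ the smallest coordinate.

\begin{theorem}
\label{th:uniform}
There are constants $0<c<C<\infty$ such that, whenever $0<z\le\min(x,y)$,
$$
c\,\sigma(x,y)\,z^{2/3}\le\Delta(x,y,z)\le C\,\sigma(x,y)\,z^{2/3}.
$$
\end{theorem}

We now compare these results with \cite{OKRM}. The two candidate equations for
the height $z(x,y,t)$ of the pile are $z_t=f_1$ and $z_t=f_2$, where
$$
f_1=\frac{z_x}{z_x-1}\,\frac{z_y}{z_y-1}\Big(1-\frac1{z_x+z_y}\Big),
\qquad
f_2=\Big(1-\frac1{z_x}-\frac1{z_y}\Big)^{-1}.
$$
The limit surface at time $t$ is $\{g=t\}$. With $\alpha=\nabla g$, we thus have
$z_t=1/\alpha_3$, $z_x=-\alpha_1/\alpha_3$ and $z_y=-\alpha_2/\alpha_3$. This gives
$f_i=z_t/\Psi_i(\alpha)$, where
\begin{equation}
\label{eq:Psi}
\Psi_2(\alpha)=\frac1{\alpha_1}+\frac1{\alpha_2}+\frac1{\alpha_3},
\qquad
\Psi_1(\alpha)=\Psi_2(\alpha)-\frac1{\alpha_1+\alpha_2+\alpha_3}.
\end{equation}
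The conjectured shape function is
$\min\{\alpha_1x+\alpha_2y+\alpha_3z:\alpha>0,\ \Psi_1(\alpha)\le1\}$. For small
$z$, its excess over $(\sqrt x+\sqrt y)^2$ is asymptotic to
$$
\min_{\alpha_3>0}\Big(\frac{\sigma(x,y)^3}{\alpha_3^2}+\alpha_3z\Big)
=3\cdot2^{-2/3}\,\sigma(x,y)\,z^{2/3}.
$$
So the conjecture has the right exponent and the right dependence on $(x,y)$, and
it would force $\gamma=3\cdot2^{-2/3}$. The second candidate, in contrast, cannot
enter the true equation even as a small admixture.

\begin{corollary}
\label{co:mix}
Let $\lambda\ne0$. Neither $z_t=(1-\lambda)f_1+\lambda f_2$ nor
$z_t=f_1^{1-\lambda}f_2^{\lambda}$ holds almost everywhere for the limit surface.
\end{corollary}

The constant $\gamma$ also governs slabs of $k$ layers. The random variable
$\cG_k$ below is the passage value across $k$ independent directed landscapes
(Definition \ref{def:gamma}).

\begin{theorem}
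\label{th:slab}
Fix $x,y>0$ and put
$$
\Theta_{n,k}=\frac{G\big(0,(\lfloor nx\rfloor,\lfloor ny\rfloor,k-1)\big)
-n(\sqrt x+\sqrt y)^2}{\sigma(x,y)\,n^{1/3}}.
$$
\begin{enumerate}[(i)]
\item For fixed $k\ge1$, $\Theta_{n,k}$ converges in law to $\cG_k(0,0;0,1)$.
\item If $k\to\infty$ and $k/n\to0$, then $k^{-2/3}\Theta_{n,k}\to\gamma$ in $L^1$.
\end{enumerate}
\end{theorem}

For $k=1$, part (i) is the theorem of \textsc{Johansson} \cite{Johansson}. Part
(ii) is a three-dimensional counterpart of the law of large numbers of
\textsc{Glynn} and \textsc{Whitt} \cite{GW} for thin rectangles.

Finally, let the weights have a law $F$ on $\R$ with mean $\mu$, variance
$\tau^2>0$ and a moment generating function that is finite near $0$. Write $g_F$
for the shape function.

\begin{theorem}
\label{th:general}
If $y,z\downarrow0$ with $z=o(y)$ and $y^{7/4}\log^{3/2}(1/y)=o(z)$, then
$$
g_F(1,y,z)-g_F(1,y,0)\sim\gamma\,\tau\,y^{-1/6}z^{2/3}.
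$$
\end{theorem}

\section{The directed landscape and its stacks}
\label{sec:DL}

From now on, $c$ and $C$ are positive finite constants that may change from line
to line. The maximum of an empty set is $-\infty$, and $e^{-\infty}=0$.

\subsection{Definitions}

We write points of $\R^2$ as $(\xi,t)$ and call $t$ the time. The \emph{directed
landscape} \cite{DOV} is a random continuous function $\cL(a;b)$, defined when $b$
is strictly later than $a$. We set $\cL(a;a)=0$, and $\cL(a;b)=-\infty$ in all
other cases. For $b-a=(\xi,t)$ with $t>0$, put $Q(a;b)=\xi^2/t$, and put
$Q(a;a)=0$. We need three facts from \cite[Section 10]{DOV}.

\begin{enumerate}[(L1)]
\item Almost surely, $\cL(a;b)\ge\cL(a;a')+\cL(a';b)$ for all $a,a',b$.
\item The law of $\cL+Q$, as a function of pairs of points, is invariant under
translations and under the shears $(\xi,t)\mapsto(\xi+rt,t)$. The map
$(\xi,t)\mapsto(r^2\xi,r^3t)$, $r>0$, multiplies $\cL$ by $r$ in law. The variable
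$\cL(0,0;0,1)$ has the GUE Tracy--Widom law.
\item (Corollary 10.7 there.) There is a random $\Gamma$ with
$\P(\Gamma>s)\le Ce^{-cs^{3/2}}$ such that, whenever $b$ is later than $a$ by a
time $t>0$,
$$
|\cL(a;b)+Q(a;b)|\le\Gamma\,t^{1/3}\log^{4/3}\Big(\frac{2m}t\Big)\log^{2/3}m,
\qquad m=|(a,b)|+2.
$$
\end{enumerate}

\begin{definition}
\label{def:gamma}
Let $\cL_1,\cL_2,\ldots$ be independent directed landscapes. A \emph{chain} is a
sequence $a_0,\ldots,a_k$ in $\R^2$ in which each $a_i$ is equal to $a_{i-1}$ or
strictly later. Its \emph{value} is $\sum_{i=1}^k\cL_i(a_{i-1};a_i)$. Let
$\cG_k(a;b)$ be the supremum of the values of the chains with $a_0=a$ and $a_k=b$.
Set
$$
\gamma_k=k^{-2/3}\,\E\,\cG_k(0,0;0,1),\qquad\gamma=\sup_{k\ge1}\gamma_k.
$$
\end{definition}

Each $\gamma_k$ is finite, by Lemma \ref{le:klayers} below. We will also see that
$\gamma_k\to\gamma$; a rate is given in \eqref{eq:rate}. Under a shear, $Q$ changes
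by a term that is additive along chains. So (L2) gives
\begin{equation}
\label{eq:mean}
\E\,\cG_k\big(a;a+(\xi,t)\big)=\gamma_k\,k^{2/3}t^{1/3}-\xi^2/t\qquad(t>0).
\end{equation}

A chain may spend all its time in one landscape. Hence
$\cG_k\ge\max_{i\le k}\cL_i$. The Tracy--Widom law is integrable and unbounded
above, so for some fixed $k_0$,
\begin{equation}
\label{eq:positive}
c_0:=k_0^{-2/3}\,\E\max_{i\le k_0}\cL_i(0,0;0,1)>0,
\qquad\text{and}\qquad\gamma\ge c_0.
\end{equation}

\subsection{Chains with free ends}

Fix $V>0$ and $A\ge1$. Consider the chains $a_0,\ldots,a_k$ contained in
$[-Ak,Ak]^2$ with $a_0\in[-1,1]^2$. From the value of such a chain, subtract $V$
times its duration, and let $\cT_k$ be the supremum of the results. Put
$$
h_k=k^{1/3}\log k,\qquad w_k=\sup_{s>0}\,(\gamma_ks^{1/3}-Vs)\ge0.
$$

\begin{lemma}
\label{le:conc}
There is $C=C(V,A)$ such that, for $k\ge3$ and $0<\theta\le1/h_k$,
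$$
\E\,e^{\theta\cT_k}\le Ck\,\exp\big(\theta kw_k+C\theta^2kh_k^2\big).
$$
\end{lemma}

What matters is that the fluctuation scale $\sqrt k\,h_k$ is $o(k)$.

\section{LPP model and stacked landscapes}
\label{sec:LPP}

\subsection{Layers and scaling}

Fix $X,Y>0$. We think of $(X,Y)$ as the planar displacement per layer. The objects
below depend on $(X,Y)$, but the constants do not. Put
$$
N=\min(X,Y),\quad\rho=\frac{\sqrt X}{\sqrt X+\sqrt Y},\quad
\sigma=\sigma(X,Y),\quad\nu=\rho(1-\rho)\sigma.
$$
Then $\nu^3=XY/g(X,Y,0)\in[N/4,N]$. We always assume $N\ge32$, so that $\nu\ge2$.
The quantity to be studied is $R=\Delta(X,Y,1)/\sigma$. By homogeneity,
\begin{equation}
\label{eq:R}
R=\frac{\Delta(x,y,z)}{\sigma(x,y)\,z^{2/3}}\qquad\text{when }(X,Y)=(x/z,y/z).
\end{equation}

For $u\in\R^2$, define three linear forms
$$
\ell(u)=\frac{u_1}\rho+\frac{u_2}{1-\rho},\quad
\xi(u)=\frac\nu2\Big(\frac{u_1}X-\frac{u_2}Y\Big),\quad
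t(u)=(1-\rho)\frac{u_1}X+\rho\frac{u_2}Y,
$$
and write $\bar u=(\xi(u),t(u))$ and $\|u\|=|\xi(u)|+|t(u)|$. We have
$\ell(X,Y)=g(X,Y,0)$ and $\ell(1,1)=\sigma/\nu$. The vector $(X,Y)$ has image
$(0,1)$, and the basis vectors $e_1,e_2$ have images in $[-1/\nu,1/\nu]^2$.

From $X=\rho^2g(X,Y,0)$, $Y=(1-\rho)^2g(X,Y,0)$ and $\sigma^2\nu=g(X,Y,0)$, one
checks that
\begin{gather}
\label{eq:forms}
2\sigma^2\xi(u)=\frac{u_1}{\rho^2}-\frac{u_2}{(1-\rho)^2},\qquad
\sigma^3t(u)=\frac{u_1}{\rho^3}+\frac{u_2}{(1-\rho)^3},\\
\label{eq:inverse}
\frac{u_1}X=t(u)+\frac{2\rho}\nu\,\xi(u),\qquad
\frac{u_2}Y=t(u)-\frac{2(1-\rho)}\nu\,\xi(u),
\end{gather}
and that, for nonzero $u\ge0$,
\begin{equation}
\label{eq:curv}
0\le\ell(u)-g(u,0)=\frac{4\sigma\,\xi(u)^2}{\big(\sqrt{u_1/X}+\sqrt{u_2/Y}\big)^2}
\le\frac{4\sigma\,\xi(u)^2}{t(u)}.
\end{equation}

For $p\le q$ in $\Z^2$, let $L_i(p,q)=G((p,i),(q,i))$ be the passage time in layer
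$i$, and let
$$
d_i(p,q)=\frac{L_i(p,q)-\ell(q-p)}\sigma.
$$
Set $d_i(p,q)=-\infty$ if $p\not\le q$. The fields $d_i$ are i.i.d., and we drop
the index when only one layer is involved. We have $d(p,p)\ge0$, and concatenation
of paths gives
\begin{equation}
\label{eq:triangle}
d(p,q)\ge d(p,r)+d(r+e_1,q)-1/\nu.
\end{equation}

A \emph{lattice chain} is a sequence $p_0\le\cdots\le p_k$ in $\Z^2$. Cutting a
path at its vertical steps shows that
$$
D_k(p,q):=\max_{p=p_0\le\cdots\le p_k=q}\ \sum_{i=1}^kd_i(p_{i-1},p_i)
=\frac{G((p,1),(q,k))-\ell(q-p)}\sigma.
$$
Let $U_k=(\lfloor kX\rfloor,\lfloor kY\rfloor)$. Concatenating independent copies
of a block of $k$ layers gives $\E\,G((0,1),(u,k))\le g(u,k)$ for lattice vectors
$u\ge0$. Since $0\le k\,g(X,Y,0)-\ell(U_k)\le\sigma/\nu$, we obtain
\begin{equation}
\label{eq:super}
\frac{\E\,D_k(0,U_k)}k\le R+\frac1{k\nu},\qquad
\lim_{k\to\infty}\frac{\E\,D_k(0,U_k)}k=R.
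\end{equation}

\subsection{One layer and the model with boundary weights}

Let $L^{m,n}$ be the planar passage time across a rectangle of $m\times n$ sites.
It has the law of the largest eigenvalue of a complex Wishart matrix
\cite{Johansson}. We use three known facts.

\begin{enumerate}[(P1)]
\item \cite[Theorem 1.4]{RRV} As $\min(m,n)\to\infty$, the variable
$(L^{m,n}-g(m,n,0))/\sigma(m,n)$ converges in law to the GUE Tracy--Widom
distribution, whatever the behaviour of $m/n$.
\item \cite[Theorem 2]{LR} For $m\ge n\ge1$ and $0<\eps\le1$,
$$
\P\big(L^{m,n}\le(1-\eps)g(m,n,0)\big)\le
C\exp\big(-c\min\{mn\eps^2,\,m^{3/2}n^{1/2}\eps^3\}\big).
$$
\item \cite[Proposition 2.1]{EJS} Let $0<r<r'<1$. Add to the rectangle a bottom
row of exponential weights of rate $r'$, a left column of rate $1-r$, and a corner
of weight $0$. The resulting passage time $\hat L\ge L^{m,n}$ satisfies
$$
\log\E\,e^{(r'-r)\hat L}=\int_r^{r'}\Big(\frac ms+\frac n{1-s}\Big)ds.
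$$
\end{enumerate}

Let $B=\{p\in\Z^2:\bar p\in[-1,1]^2\}$. This finite set is symmetric and contains
$0$. Define
$$
M(q)=\max\{d(p,q'):p\in B,\ q'\in q+B\}.
$$
Note that $M(q)=-\infty$ if $t(q)<-2$.

\begin{lemma}
\label{le:one}
\begin{enumerate}[(i)]
\item For each $A\ge1$ there are $N_0,c,C$ with the following property. If
$N\ge N_0$ and $u\in\Z^2$ satisfies $|\xi(u)|\le A$ and $1/A\le t(u)\le A$, then
$\P(d(0,u)\le-s)\le Ce^{-cs}$ for all $s\ge0$.
\item There are $N_0,C$ such that, for $N\ge N_0$, $0<\theta\le1$ and $q\in\Z^2$,
$$
\E\,e^{\theta M(q)}\le C\exp\big(-\theta^2|\xi(q)|+\theta^3t(q)\big).
$$
\end{enumerate}
\end{lemma}

\subsection{Blocks of layers}

Fix $V>0$. For $\kappa\ge0$ and a lattice chain $\pi=(p_0,\ldots,p_k)$, set
$$
H^\kappa(\pi)=\sum_{i=1}^k\Big[d_i(p_{i-1},p_i)-V\,t(p_i-p_{i-1})
+\kappa\|p_i-p_{i-1}\|\Big].
$$
The bonus $\kappa$ will serve to discard chains that wander far. Define
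\begin{gather*}
W_k^\kappa(q)=\max\{H^\kappa(\pi):p_0\in B,\ p_k\in q+B\},\qquad
Z_k^\kappa=\sup_{q\in\Z^2}W_k^\kappa(q),\\
\Phi_k^\kappa(\theta)=\frac1{|B|}\sum_{q\in\Z^2}\E\,e^{\theta W_k^\kappa(q)}.
\end{gather*}

If $\bar p$ and $\bar p'$ lie in the same unit square, then $p-p'\in B$. So a unit
square contains at most $|B|$ of the points $\bar p$, and for any $\psi\ge0$,
\begin{equation}
\label{eq:count}
\frac1{|B|}\sum_{q\in\Z^2}\psi(q)\le
\sum_{j\in\Z^2}\ \sup\big\{\psi(q):\bar q\in j+[0,1)^2\big\},
\end{equation}
where empty squares contribute $0$.

\begin{lemma}
\label{le:block}
\begin{enumerate}[(i)]
\item For all $k\ge1$ and $\theta>0$,
$$
R\le V+\frac1{k\theta}\log\Phi_k^0(\theta).
$$
\item There are $\theta_0\in(0,1]$, $\kappa>0$, $K>0$ and $N_0$, depending only on
$V$, such that for $N\ge N_0$ and $k\ge1$,
$$
\E\,e^{\theta_0Z_k^\kappa}\le\Phi_k^\kappa(\theta_0)\le e^{Kk}.
$$
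\end{enumerate}
\end{lemma}

\subsection{The Brownian coupling}

Let $S_j$ be the partial sums of i.i.d.\ variables of law $F$, standardized to have
mean $0$ and variance $1$. By \cite{KMT}, they can be coupled with a standard
Brownian motion $\beta$ so that
$$
\P\Big(\max_{j\le r}|S_j-\beta(j)|>C\log r+s\Big)\le Ce^{-cs}\qquad(s\ge0).
$$
Adding the oscillation of $\beta$ on unit intervals, we get, for integers $r\ge2$,
\begin{equation}
\label{eq:KMT}
\E\,e^{c\eps_r}\le r^C,\qquad
\eps_r=\sup_{0\le s\le r}|S_{\lfloor s\rfloor}-\beta(s)|.
\end{equation}
The constants depend only on $F$.

\begin{lemma}
\label{le:compare}
There is $C=C(F)$ such that, for $0\le z\le y\le1/2$ with $y>0$,
$$
\Big|\frac{g_F(1,y,z)-\mu(1+y+z)}\tau-\big(g(1,y,z)-(1+y+z)\big)\Big|
\le Cy\log\frac1y.
$$
\end{lemma}

\subsection{From layers to landscapes}

\begin{definition}
A sequence of pairs $(X,Y)$, indexed by $n$, is \emph{admissible} if $N\to\infty$
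and either $X/Y$ is constant or $Y^{7/6}X^{-1/2}\log X\to0$.
\end{definition}

\begin{lemma}
\label{le:coupling}
Along an admissible sequence, the fields $d_i$ can be coupled with the landscapes
$\cL_i$ so that the following holds almost surely. For every $i$ and all lattice
points with $\bar p_n\to a$ and $\bar q_n\to b$,
$$
\limsup_{n\to\infty}d_i(p_n,q_n)\le\cL_i(a;b).
$$
If $b$ is strictly later than $a$, then $d_i(p_n,q_n)\to\cL_i(a;b)$.
\end{lemma}

The upper bound must include pairs at equal times, since a lattice chain may cross
a layer very quickly.

\begin{lemma}
\label{le:klayers}
Fix $k\ge1$ and $s>0$. Along an admissible sequence, let $u_n\in\Z^2$ satisfy
$\bar u_n\to(0,s)$. Then $D_k(0,u_n)$ converges in law to $\cG_k(0,0;0,s)$, and
its first two moments converge to those of the limit, which are finite.
\end{lemma}

\section{Proofs}
\label{sec:proofs}

\subsection{Proof of Lemma \ref{le:conc}}

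Write $h=h_k\ge1$ and $\Lambda=[-Ak-3,Ak+3]^2$. The function
$t^{1/3}\log^{4/3}(m/t)$ is at most $Cm^{1/3}$ on $(0,m]$. So (L3) provides
i.i.d.\ variables $\Gamma_i$, with $\Gamma_i$ a function of $\cL_i$, such that
\begin{equation}
\label{eq:window}
|\cL_i(a;b)+Q(a;b)|\le h\,\Gamma_i
\end{equation}
for all $a,b\in\Lambda$ with $b=a$ or $b$ strictly later than $a$. Their law does
not depend on $k$, and all their exponential moments are finite.

Let $o=(0,-2)$ and $J=\{j\in\Z^2\cap\Lambda:j_2\ge0\}$. For $j\in J$, let $\cX_j$
be the supremum of the values of the chains from $o$ to $j$ contained in $\Lambda$,
minus $V(j_2+2)$. By \eqref{eq:mean},
$$
\E\,\cX_j\le\gamma_kk^{2/3}(j_2+2)^{1/3}-V(j_2+2)\le kw_k.
$$

By \eqref{eq:window}, replacing $\cL_i$ by an independent copy changes $\cX_j$ by
at most $h(\Gamma_i+\Gamma_i')$. Reveal the landscapes one at a time. The $i$-th
increment of the Doob martingale of $\cX_j$ is then bounded in absolute value by
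$h(\Gamma_i+\E\Gamma_i)$, and $\Gamma_i$ is independent of the past. Using
$e^s\le1+s+s^2e^{|s|}$ and $\theta h\le1$ for each increment, we find
\begin{equation}
\label{eq:azuma}
\E\,e^{2\theta\cX_j}\le\exp\big(2\theta kw_k+C\theta^2kh^2\big).
\end{equation}

Now take a chain from the definition of $\cT_k$, with $a_k=(\xi_k,t_k)$. Replace
$a_0$ by $o$, and replace $a_k$ by $j=(\lfloor\xi_k\rfloor,\lceil t_k\rceil+1)\in J$.
Both $Q(o;a_0)$ and $Q(a_k;j)$ are at most $1$. By (L1) and \eqref{eq:window}, the
value decreases by at most $2+h(\Gamma_1+\Gamma_k)$. The duration increases by at
most $5$. Therefore
$$
\cT_k\le\max_{j\in J}\cX_j+2+5V+h(\Gamma_1+\Gamma_k).
$$
The Cauchy--Schwarz inequality gives
$\E\,e^{\theta\cT_k}\le C(\sum_{j\in J}\E\,e^{2\theta\cX_j})^{1/2}$. Since
$|J|\le Ck^2$, the lemma follows from \eqref{eq:azuma}.

\subsection{Proof of Lemma \ref{le:one}}

(i) For $m\ge n$ we have $\sigma(m,n)/g(m,n,0)\ge c\,m^{-1/2}n^{-1/6}$. Apply (P2)
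with $\eps=s\,\sigma(m,n)/g(m,n,0)$; if $\eps>1$, the event below is empty. This
gives
$$
\P\big(L^{m,n}\le g(m,n,0)-s\,\sigma(m,n)\big)\le Ce^{-cs}\qquad(s\ge0),
$$
and by symmetry the bound holds for all $m,n\ge1$.

For large $N$, \eqref{eq:inverse} shows that $u_1/X$ and $u_2/Y$ lie in
$[1/(2A),2A]$. The rectangle of $L(0,u)$ has sides $(m,n)=u+(1,1)$, so
$\sigma(m,n)\le C\sigma$. By \eqref{eq:curv}, $g(m,n,0)\ge\ell(u)-4A^3\sigma$. This
proves (i).

\medskip
(ii) We first treat fixed endpoints. Let $u\ge0$ and $v=u+(1,1)$. For $|s|\le1$ we
have $|s|/\sigma\le\frac12\min(\rho,1-\rho)$, because $\nu\ge2$. Apply the identity
$$
\frac1{\rho+\delta}=\frac1\rho-\frac\delta{\rho^2}
+\frac{\delta^2}{\rho^2(\rho+\delta)}
$$
with $\delta=s/\sigma$, and its analogue for $1-\rho$ with $\delta=-s/\sigma$. By
\eqref{eq:forms},
$$
\frac{v_1}{\rho+s/\sigma}+\frac{v_2}{1-\rho-s/\sigma}
\le\ell(v)+\sigma\big(-2\xi(v)s+2t(v)s^2\big).
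$$
Use (P3) with $[r,r']=[\rho,\rho+\theta/\sigma]$ if $\xi(v)\ge0$, and with
$[r,r']=[\rho-\theta/\sigma,\rho]$ otherwise. We get
\begin{equation}
\label{eq:mgf}
\log\E\,e^{\theta d(0,u)}\le\frac\theta\nu-\theta^2|\xi(v)|+\frac23\theta^3t(v)
\le3-\theta^2|\xi(u)|+\theta^3t(u).
\end{equation}
The final bound also holds when $u\not\ge0$, since then $d(0,u)=-\infty$.

We next free the endpoints. Let $U=U_3$. By (i) with $A=5$, there is $C_0$ such
that, for large $N$, each of the variables
$$
d(-U,p-e_1)\quad(p\in B),\qquad d(q'+e_1,q+U)\quad(q'\in q+B)
$$
is at least $-C_0$ with probability at least $1/2$.

Call $p_1+p_2$ the \emph{level} of a site $p$, and fix $s\in\R$. List the points of
$q+B$ in order of nondecreasing level. On $\{M(q)>s\}$, select the first $q'$ for
which $\max_{p\in B}d(p,q')>s$. The event that a given $q'$ is selected depends only
on weights at levels at most that of $q'$. It is thus independent of
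$d(q'+e_1,q+U)$. Summing over $q'$ and using \eqref{eq:triangle},
$$
\P\Big(\max_{p\in B}d(p,q+U)>s-C_0-1\Big)\ge\tfrac12\,\P(M(q)>s).
$$

Now list $B$ in order of nonincreasing level, and select the first $p$ for which
$d(p,q+U)>s-C_0-1$. The event that a given $p$ is selected is independent of
$d(-U,p-e_1)$. Hence
$$
\P\big(d(-U,q+U)>s-2C_0-2\big)\ge\tfrac14\,\P(M(q)>s).
$$
Multiply by $\theta e^{\theta s}$ and integrate over $s\in\R$. This yields
$\E\,e^{\theta M(q)}\le C\,\E\,e^{\theta d(0,q+2U)}$. Since $\bar U$ is bounded,
\eqref{eq:mgf} completes the proof.

\subsection{Proof of Lemma \ref{le:block}}

We first show that, for all $\kappa\ge0$ and $\theta>0$,
\begin{equation}
\label{eq:submult}
\E\,e^{\theta Z_k^\kappa}\le\Phi_k^\kappa(\theta),\qquad
\Phi_{k+j}^\kappa(\theta)\le\Phi_k^\kappa(\theta)\,\Phi_j^\kappa(\theta).
\end{equation}
Since $B$ is symmetric, every point lies in $r+B$ for exactly $|B|$ values of $r$.
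So any chain $\pi$ of $k$ steps that starts in $B$ satisfies
$e^{\theta H^\kappa(\pi)}\le|B|^{-1}\sum_re^{\theta W_k^\kappa(r)}$. This gives the
first inequality.

For the second, let $W'(r,q)$ be the maximum of $H^\kappa$ over chains from $r+B$
to $q+B$, computed in the layers $k+1,\ldots,k+j$. Cut an optimal chain for
$W_{k+j}^\kappa(q)$ at its point $p_k$. The same counting gives
$$
e^{\theta W_{k+j}^\kappa(q)}\le\frac1{|B|}\sum_{r\in\Z^2}
e^{\theta W_k^\kappa(r)}\,e^{\theta W'(r,q)}.
$$
The variable $W'(r,q)$ is independent of $W_k^\kappa(r)$ and has the law of
$W_j^\kappa(q-r)$. Taking expectations and summing over $q$ proves
\eqref{eq:submult}.

\medskip
(i) We have $D_{jk}(0,U_{jk})\le Vjk+Z_{jk}^0$. By Jensen's inequality and
\eqref{eq:submult},
$$
\E\,D_{jk}(0,U_{jk})\le Vjk+\frac j\theta\log\Phi_k^0(\theta).
$$
Divide by $jk$, let $j\to\infty$ and use \eqref{eq:super}.

\medskip
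(ii) Take $\theta_0=\min(1,\sqrt V/2)$ and $\kappa=\min(\theta_0/2,V/4)$. Since
$t(u)\ge0$ for $u\ge0$,
$$
W_1^\kappa(q)\le M(q)-(V-\kappa)t(q)+\kappa|\xi(q)|+C.
$$
We have $\theta_0-\kappa\ge\theta_0/2$ and $V-\kappa-\theta_0^2\ge V/2$, and
$M(q)=-\infty$ when $t(q)<-2$. So Lemma \ref{le:one}(ii) gives
$\E\,e^{\theta_0W_1^\kappa(q)}\le Ce^{-c\|q\|}$, with constants depending only on
$V$. By \eqref{eq:count}, $\Phi_1^\kappa(\theta_0)\le e^K$ for some $K=K(V)$. Now
apply \eqref{eq:submult}.

\subsection{Proof of Lemma \ref{le:compare}}

Let $r=\lceil1/y\rceil$. Partition every line parallel to the first axis into
blocks of $r$ consecutive sites. Independently in each block, couple the
standardized weights of law $F$ and the standardized exponential weights with the
same Brownian motion, as in \eqref{eq:KMT}. Let $\eps$ be the largest difference
between the two sequences of partial sums in the block. These variables are i.i.d.,
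and $\E\,e^{c\eps}\le r^C$.

A directed path from $0$ to $(n,\lfloor ny\rfloor,\lfloor nz\rfloor)$ meets each
block in an interval. Its two standardized weights therefore differ by at most
$2\sum\eps$, summed over the blocks it visits. These blocks form a directed path of
$m\le3ny+1$ blocks, for which there are at most $3^m$ choices. By Jensen's
inequality, the expected maximum of $\sum\eps$ is at most
$c^{-1}m(\log3+C\log r)$.

All paths to the given endpoint have the same number of sites, so standardizing
the weights acts affinely on the passage time. Dividing by $n$ and letting
$n\to\infty$ proves the lemma.

\subsection{Proof of Lemma \ref{le:coupling}}

We first check that $d$, read in the coordinates $\bar u$, converges in law to
$\cL$, uniformly on compact sets of pairs with strictly increasing times.

If $X/Y$ is constant, this is \cite[Theorem 1.7]{DV}. That theorem has the same
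centering $\ell$ and the same scale $\sigma$, but uses the coordinates
$(\xi(u),u_2/Y)$. By \eqref{eq:inverse}, these differ from $\bar u$ by $o(1)$ on
compact sets, which is harmless because $\cL$ is continuous.

Suppose now that $Y^{7/6}X^{-1/2}\log X\to0$. We follow \cite{BM,MZ}. Here
$\sigma\sim X^{1/2}Y^{-1/6}$ and $\nu\sim Y^{1/3}$. A compact set of points $\bar u$
involves $O(Y)$ rows of $O(X)$ sites. Couple the centred weights of each row $j$
with an independent Brownian motion $\beta_j$ as in \eqref{eq:KMT}, with error
$\eps^{(j)}$. Let
$$
L^{\rm Br}(p,q)=\sup\sum_{j=p_2}^{q_2}\big(\beta_j(s_j)-\beta_j(s_{j-1})\big),
$$
the supremum being over real $p_1=s_{p_2-1}\le\cdots\le s_{q_2}=q_1$. Rounding the
$s_j$ down produces a lattice path, and every lattice path arises in this way. A
single centred weight of row $j$ is at most $2\eps^{(j)}$ in absolute value. Hence,
with $u=q-p$,
$$
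\big|L(p,q)-(u_1+u_2+1)-L^{\rm Br}(p,q)\big|\le4\sum_j\eps^{(j)}.
$$
The right side has mean $O(Y\log X)=o(\sigma)$. Moreover
$\ell(u)-u_1-u_2=\sqrt{XY}\,(u_1/X+u_2/Y)$. Up to errors that vanish uniformly in
probability, and a factor tending to $1$, $d(p,q)$ therefore equals
$$
Y^{1/6}\Big(\frac{L^{\rm Br}(p,q)}{\sqrt X}
-\sqrt Y\Big(\frac{u_1}X+\frac{u_2}Y\Big)\Big).
$$
After Brownian scaling, this is rescaled Brownian LPP with $Y$ lines per unit time.
It converges to $\cL$ by \cite[Theorem 11.1]{DOV}, in the coordinates
$\big(\frac12Y^{1/3}(u_1/X-u_2/Y),\,u_2/Y\big)$. These are again $\bar u+o(1)$.
Replacing $Y$ by its integer part changes the expression and the coordinates by
$o(1)$.

In both cases, Skorokhod's representation, applied independently to each layer,
gives a coupling under which the convergence is almost sure. This proves the last
assertion of the lemma. If $b$ is strictly earlier than $a$, then eventually
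$p_n\not\le q_n$ and $d_i(p_n,q_n)=-\infty$.

It remains to treat points $a,b$ with equal times. Let $a^\delta=a-(0,\delta)$ with
$\delta>0$, and choose lattice points $r_n$ with $\bar r_n\to a^\delta$. By
\eqref{eq:triangle},
$$
d_i(p_n,q_n)\le d_i(r_n,q_n)-d_i(r_n,p_n-e_1)+\frac1\nu
\ \longrightarrow\ \cL_i(a^\delta;b)-\cL_i(a^\delta;a).
$$
Let $\delta\downarrow0$. By (L3), the right side tends to $0$ if $a=b$, and to
$-\infty$ otherwise.

\subsection{Proof of Lemma \ref{le:klayers}}

Take $V=1$, and take $\kappa$ from Lemma \ref{le:block}(ii). Since $d_i(p,p)\ge0$,
$$
d_1(0,u_n)\le D_k(0,u_n)\le Z_k^\kappa+t(u_n).
$$
By Lemmas \ref{le:one}(i) and \ref{le:block}(ii), both tails of $D_k(0,u_n)$ decay
exponentially, uniformly in large $n$. So it suffices to prove convergence in
probability under the coupling of Lemma \ref{le:coupling}.

Any chain from $(0,0)$ to $(0,s)$ is a limit of lattice chains from $0$ to $u_n$,
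with repeated points approximated by repeated points. Hence
$\liminf D_k(0,u_n)\ge\cG_k(0,0;0,s)$ almost surely.

Let $D^A$ be the maximum defining $D_k(0,u_n)$, restricted to lattice chains with
all $\bar p_i\in[-A,A]^2$. By compactness and Lemma \ref{le:coupling},
$\limsup D^A\le\cG_k(0,0;0,s)$ almost surely. For any other lattice chain,
$\sum_i\|p_i-p_{i-1}\|\ge A$, so that
$\sum_id_i(p_{i-1},p_i)\le Z_k^\kappa+t(u_n)-\kappa A$. By the tail bounds,
$\limsup_n\P(D^A\ne D_k(0,u_n))\to0$ as $A\to\infty$. This concludes the proof.

\subsection{Proof of Theorem \ref{th:uniform}}

Lemma \ref{le:block} with $V=1$ and $k=1$ gives $R\le1+K/\theta_0$ for large $N$.

For the lower bound, let $k=k_0$ be as in \eqref{eq:positive}, and consider any
sequence with $N\to\infty$. For $v=U_k+(1,1)$ we have
$\sigma(v)/\sigma\to k^{1/3}$ and $0\le g(v,0)-\ell(U_k)\le\sigma/\nu$. By (P1), the
independent variables $d_i(0,U_k)$ converge in law to $k^{1/3}\cL_i(0,0;0,1)$.
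Their negative parts are uniformly integrable by Lemma \ref{le:one}(i). Since
$D_k(0,U_k)\ge\max_{i\le k}d_i(0,U_k)$, Fatou's lemma and \eqref{eq:super} give
$\liminf R\ge c_0$.

Hence $c\le R\le C$ for all $N\ge N_0$, for some $N_0$. By \eqref{eq:R}, this is
the theorem for $z\le z_0:=\min(x,y)/N_0$. For $z_0<z\le N_0z_0$, monotonicity and
concavity give
$$
\Delta(x,y,z_0)\le\Delta(x,y,z)\le N_0\,\Delta(x,y,z_0),
$$
which covers the remaining range.

\subsection{Proof of Theorem \ref{th:main}}

By \eqref{eq:R}, it is enough to prove that $0<\gamma<\infty$ and that
\begin{equation}
\label{eq:goal}
R\to\gamma\quad\text{along every admissible sequence.}
\end{equation}
Fix such a sequence. By \eqref{eq:super}, Lemma \ref{le:klayers} and
\eqref{eq:mean}, for every $k$,
$$
\liminf R\ge\frac1k\,\E\,\cG_k(0,0;0,k)=\gamma_k.
$$
So $\liminf R\ge\gamma$. Theorem \ref{th:uniform} now shows that $\gamma<\infty$,
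and $\gamma>0$ by \eqref{eq:positive}.

For the upper bound, choose $V=\gamma/3$. Take $\theta_0,\kappa,K$ from Lemma
\ref{le:block}(ii), and set $A=\max\{1,2K/(\kappa\theta_0)\}$. Fix a large integer
$k$ and put
$$
\theta=\frac1{h_k}\sqrt{\frac{\log k}k}.
$$
Then $\theta\le1/h_k$ and $\theta<\theta_0$. The constants below do not depend on
$k$.

Let $T_k$ be the maximum of $H^0$ over lattice chains with $p_0\in B$ and all
$\bar p_i\in[-Ak,Ak]^2$. Consider a lattice chain from $B$ to $q+B$ that leaves this
window. Its length $\sum_i\|p_i-p_{i-1}\|$ is at least $Ak-1$, and also at least
$\|q\|-4$. It is therefore at least $(Ak+\|q\|-5)/2$. Consequently
$$
e^{\theta W_k^0(q)}\le\mathbf 1_{\{\bar q\in[-Ak-1,Ak+1]^2\}}\,e^{\theta T_k}
+\exp\Big(\theta Z_k^\kappa-\frac{\theta\kappa}2(Ak+\|q\|-5)\Big).
$$
By Jensen's inequality and Lemma \ref{le:block}(ii),
$\E\,e^{\theta Z_k^\kappa}\le e^{\theta Kk/\theta_0}\le e^{\theta\kappa Ak/2}$.
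Summing over $q$ with the help of \eqref{eq:count}, we get
\begin{equation}
\label{eq:Phi}
\Phi_k^0(\theta)\le Ck^2\,\E\,e^{\theta T_k}+C\theta^{-2}.
\end{equation}

Now let $n\to\infty$ with $k$ fixed. Under the coupling of Lemma
\ref{le:coupling}, compactness gives $\limsup T_k\le\cT_k$ almost surely. The
variables $e^{\theta T_k}$ are uniformly integrable, because $T_k\le Z_k^\kappa$ and
$\theta<\theta_0$. Hence $\limsup\E\,e^{\theta T_k}\le\E\,e^{\theta\cT_k}$.

Insert Lemma \ref{le:conc} in \eqref{eq:Phi}. Since $\theta^2kh_k^2=\log k$,
$\theta^{-2}\le k^3$ and $w_k\ge0$,
$$
\limsup_{n\to\infty}\Phi_k^0(\theta)\le k^Ce^{\theta kw_k}.
$$
Lemma \ref{le:block}(i) then gives
$$
\limsup R\le\frac\gamma3+w_k+\frac{C\log k}{k\theta}
=\frac\gamma3+w_k+Ck^{-1/6}\log^{3/2}k.
$$

Write $\gamma_k^+=\max(\gamma_k,0)\le\gamma$. A direct maximization gives
$w_k=\frac23\gamma_k^+(\gamma_k^+/\gamma)^{1/2}\le\frac23\gamma_k^+$. Altogether,
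$$
\gamma\le\liminf R\le\limsup R\le
\frac\gamma3+\frac23\gamma_k^++Ck^{-1/6}\log^{3/2}k.
$$
Letting $k\to\infty$ proves \eqref{eq:goal}. The same inequalities show that, for
large $k$,
\begin{equation}
\label{eq:rate}
0\le\gamma-\gamma_k\le Ck^{-1/6}\log^{3/2}k.
\end{equation}

\subsection{Proof of Corollary \ref{co:mix}}

Suppose that one of the two equations holds almost everywhere. By Fubini's theorem,
we may fix $x,y>0$ and a sequence $z\downarrow0$ along which $g$ is differentiable
at $(x,y,z)$ and the equation holds. Let $\alpha=\nabla g(x,y,z)$ and
$m=1/\alpha_1+1/\alpha_2$. Constants may now depend on $x$, $y$ and $\lambda$.

By concavity and homogeneity, $\alpha\cdot w\ge g(w)$ for all $w\ge0$, with equality
at $(x,y,z)$. In particular every $\alpha_i$ is at least $1$, and $\alpha_1,\alpha_2$
stay bounded. The choice $w=(\alpha_1^{-2},\alpha_2^{-2},0)$ gives $m\le1$, and the
choice $w=(x,y,0)$ gives $\alpha_3z\le\Delta(x,y,z)$. By the Cauchy--Schwarz
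inequality,
$$
g(x,y,0)\le m(\alpha_1x+\alpha_2y)\le m\,g(x,y,z).
$$
Theorem \ref{th:uniform} therefore yields $1-m\le Cz^{2/3}$ and
$\alpha_3\le Cz^{-1/3}$. It follows that $0\le1-m\le C\alpha_3^{-2}$. Moreover
$\alpha_3\to\infty$, since $\Delta$ is concave in $z$ and $\Delta(x,y,z)/z\to\infty$.

By \eqref{eq:Psi},
$$
\Psi_1(\alpha)=1+O(\alpha_3^{-2}),\qquad
\Psi_2(\alpha)=1+\alpha_3^{-1}+O(\alpha_3^{-2}).
$$
The two equations read $(1-\lambda)/\Psi_1+\lambda/\Psi_2=1$ and
$\Psi_1^{1-\lambda}\Psi_2^\lambda=1$. Each implies
$\lambda\alpha_3^{-1}=O(\alpha_3^{-2})$. So $\lambda=0$, a contradiction.

\subsection{Proof of Theorem \ref{th:slab}}

(i) Apply Lemma \ref{le:klayers} with $(X,Y)=(nx,ny)$ and $u_n=U_1$.

\medskip
(ii) Take $(X,Y)=(nx/k,ny/k)$, which is an admissible sequence. Then
$k^{-2/3}\Theta_{n,k}$ has the law of $D/k+o(1)$, where $D=D_k(0,U_k)$ and the error
is deterministic. By \eqref{eq:super} and \eqref{eq:goal},
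$\limsup\E D/k\le\gamma$.

Fix $j\ge1$ and let $m=\lfloor k/j\rfloor-1$. Restrict the maximum defining $D$ to
lattice chains with $p_{ij}=U_{ij}$ for $i\le m$. This gives
$$
D\ge\sum_{i=1}^mD^{(i)}+d_k(U_{mj},U_k),
$$
where the $D^{(i)}$ are independent and $D^{(i)}$ has the law of
$D_j(0,U_{ij}-U_{(i-1)j})$. The negative part of the last term has bounded mean, by
Lemma \ref{le:one}(i).

Each vector $U_{ij}-U_{(i-1)j}$ is within $1$ of $j(X,Y)$ in each coordinate. By
Lemma \ref{le:klayers} and \eqref{eq:mean}, the means of the $D^{(i)}$ tend to
$j\gamma_j$ and their variances stay bounded, uniformly in $i$. So
$k^{-1}\sum_iD^{(i)}\to\gamma_j$ in $L^2$, and $\E(\gamma_j-D/k)^+\to0$.

Since $\gamma=\sup_j\gamma_j$, it follows that $\E(\gamma-D/k)^+\to0$. Together with
$\limsup\E D/k\le\gamma$, this gives convergence in $L^1$.

\subsection{Proof of Theorem \ref{th:general}}

Take any sequence $(y,z)$ as in the statement, and set $(X,Y)=(1/z,y/z)$. Then
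$N\to\infty$. Eventually $z\ge y^2$, so
$$
Y^{7/6}X^{-1/2}\log X\le2\,y^{7/6}z^{-2/3}\log(1/y)\to0.
$$
The sequence is thus admissible. Since $\sigma(1,y)\sim y^{-1/6}$, \eqref{eq:R} and
\eqref{eq:goal} give $\Delta(1,y,z)\sim\gamma\,y^{-1/6}z^{2/3}$.

Apply Lemma \ref{le:compare} at $(1,y,z)$ and at $(1,y,0)$, and subtract:
$$
g_F(1,y,z)-g_F(1,y,0)=\tau\,\Delta(1,y,z)+(\mu-\tau)z+O\big(y\log(1/y)\big).
$$
Under the hypotheses, the last two terms are $o(y^{-1/6}z^{2/3})$. This proves the
theorem.

\end{document}
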